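\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\eps}{\epsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\title{Simple Permutations Mix for Simple Reasons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brodsky and Hoory proved that a product of $\tilde O(n^2k^2)$ random simple
permutations of $\{0,1\}^n$ is almost $k$-wise independent. We give a short,
self-contained proof, which shows that $O(n^2k)$ factors are enough for every
$k\le 2^n-2$. It rests on a degree count for Boolean polynomials and a
calculation in the symmetric group on four points. The proof also shows that
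the spectral gap of the underlying walk is $\Theta(1/n)$ for all such $k$, as
Brodsky and Hoory conjectured. This includes the Cayley graph of the
alternating group on $2^n$ points.
\end{abstract}

A block cipher is built from many small reversible steps, in the hope that
their product behaves like a random permutation. One part of this hope can be
proved without computational assumptions. This is almost {\em $k$-wise
independence}: the images of any $k$ distinct inputs should be nearly uniform
among all $k$-tuples of distinct strings. A related question from the theory
of expanders asks how well a small explicit set of permutations can expand
when it acts on such tuples.

Both questions concern one random walk $P$. Its states are the $k$-tuples of
distinct $n$-bit strings. A step draws a {\em simple permutation}, which adds
to one bit a Boolean function of two other bits, and applies it to all $k$
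strings. The first question asks for the mixing time $\tau(\eps)$ of this
walk, and the second for its spectral gap $\gap(P)$.

Polynomial bounds are due to Gowers~\cite{Go96} and to Hoory et
al.~\cite{HMMR05}. The two main theorems of Brodsky and Hoory~\cite{BH08}
improve them to\footnote{Here $\tilde O$ hides powers of $\log n$ and
$\log k$. Throughout, $0<\eps\le1/2$ and $n\ge6$. The latter excludes only
finitely many pairs $(n,k)$.}
\begin{equation}\label{bh:eqn}
\tau(\eps)=\tilde O(n^2k^2\log(1/\eps))\ \text{ for }k\le2^{n/50},
\qquad
1/\gap(P)=O(n^2k)\ \text{ for }k\le2^n-2.
\end{equation}
Their proof builds multicommodity flows from randomized circuits, and for the
first bound it also restricts the walk to generic states. Three later
arguments give the first bound or a better one. He and O'Donnell~\cite{HO24}
obtain $1/\gap(P)=O(nk\log k)$ by an induction on $n$ that starts from the
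second bound in~(\ref{bh:eqn}). Gretta, He and Pelecanos~\cite{GHP25} combine
the flows of~\cite{BH08} with a log-Sobolev inequality and obtain
$\tau(\eps)=\tilde O(nk\log(1/\eps))$ for $k\le2^{n/50}$. Chen et
al.~\cite{CHH24}, working with arbitrary $3$-bit gates, bound the inverse gap
by $O(n^3)$ for all $k$, and by $O(n\log^3(nk))$ for $k$ up to order
$2^{n/6.1}$. They rely on Kassabov's expanders for the alternating
groups~\cite{Ka07a}. Thus each of these arguments builds on either~\cite{BH08}
or~\cite{Ka07a}. Using only textbook facts about representations of finite
groups, we prove the following two theorems, which contain~(\ref{bh:eqn}).

\begin{theorem}\label{mix:theorem}
$\tau(\eps)=O\big(n\,(nk+\log(1/\eps))\big)$ for all $1\le k\le2^n-2$.
\end{theorem}

\begin{theorem}\label{gap:theorem}
$n\le1/\gap(P)\le2048\,n$ for all $1\le k\le2^n-2$.
\end{theorem}

A gap of order $1/n$ for all $k$ is conjectured in the last section
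of~\cite{BH08}, and we know of no earlier proof.

The proof uses an auxiliary shuffle of the cube: choose a direction $u\ne0$
and swap a random even number of the pairs $\{x,x+u\}$. Apart from the parity
condition, this is one round of the swap-or-not shuffle of Hoang, Morris and
Rogaway~\cite{HMR12}. There are two steps, and $k$ appears in neither.

The first step shows that the shuffle has gap at least $1/4$. We square its
Laplacian and collect the terms in triples. This is the method of
Knabe~\cite{Kn88}, in the form used by Caputo~\cite{Ca08}. The work closest to
ours in method is that of Baer and Haah~\cite{BaHa26}, who apply it to random
Pauli rotations and deduce optimal gaps for random quantum circuits.

The second step shows that a vector almost fixed by the simple permutations is
almost fixed by the shuffle. Its core is a finite version of the relative
property~(T) argument of Burger~\cite{Bu91} and Shalom~\cite{Sh99}. Up to the
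constant, that core is a special case of an estimate of
Kassabov~\cite[Section 2]{Ka07b}. Over $\F$ it has a short proof, which we
give in full. The use of almost fixed vectors to study reversible circuits
comes from~\cite{CHH24}.

Since we control each transition probability up to a relative error, the
result extends to adaptive adversaries.

\begin{corollary}\label{adaptive:corollary}
For $k\le2^n-2$, a product of $O(n(nk+\log(1/\eps)))$ random simple
permutations cannot be distinguished from a uniform permutation with advantage
$\eps$ by $k$ adaptive queries to the permutation and its inverse.
\end{corollary}

\section{Preliminaries}

Let $X=\F^n$ and $N=2^n$, and let $X^{(k)}$ be the set of $k$-tuples of
distinct elements of $X$. A {\em plane} is a two-dimensional linear subspace
of $X$. The mixing time $\tau(\eps)$ is the least number of steps after which
the walk, from any start, has total variation distance less than $\eps$ from
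the uniform distribution on $X^{(k)}$. The gap is $1$ minus the largest
eigenvalue of $P$ on the functions that sum to zero.

All representations are finite-dimensional and unitary. We use two standard
facts. A representation of a finite group is an orthogonal sum of irreducible
ones, which are one-dimensional if the group is abelian. The irreducible
representations of a direct product are the tensor products of irreducible
representations of the factors. We write $S\succeq T$ if $S-T$ is positive
semidefinite.

Let $v$ be a vector in a representation of $\Sym(X)$. For a subgroup $H$, the
average $\Pi_H=|H|^{-1}\sum_{h\in H}h$ is the orthogonal projection onto the
vectors fixed by $H$. Let $d_v(H)$ be the distance from $v$ to these vectors,
so that
\[
d_v(H)^2=\|v-\Pi_Hv\|^2=\langle v,(I-\Pi_H)v\rangle .
\]
Passing to a subgroup of $H$ cannot increase this distance.

\begin{lemma}\label{basic:lemma}
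{\rm(a)} If $s_1,\dots,s_r$ commute, then
$d_v(\gen{s_1,\dots,s_r})^2\le\sum_i d_v(\gen{s_i})^2$.

{\rm(b)} If $H,K$ are subgroups and $h\in H$, then
$d_v(hKh^{-1})\le d_v(K)+2d_v(H)$.
\end{lemma}

\begin{proof}
(a) The projections $\Pi_{\gen{s_i}}$ commute, and their product is
$\Pi_{\gen{s_1,\dots,s_r}}$. In a common eigenbasis the inequality
$\sum_i(I-\Pi_{\gen{s_i}})\succeq I-\prod_i\Pi_{\gen{s_i}}$ is the union bound.

(b) The vector $h\Pi_Kv$ is fixed by $hKh^{-1}$ and lies at distance $d_v(K)$
from $hv$. Both $hv$ and $v$ lie at distance $d_v(H)$ from $\Pi_Hv$.
\end{proof}

\section{Composing simple permutations}

For distinct coordinates $i,j,l$, let $G_{ijl}$ be the group of the $16$ maps
\[
x\mapsto x+f(x_j,x_l)\,e_i,\qquad f:\F^2\to\F ,
\]
where $e_i$ is the $i$-th unit vector. The elements of these groups form the
family $\Sigma$ of (width $2$) simple permutations. A step of $P$ chooses
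$(i,j,l)$ and $f$ uniformly. Hence, as an operator on functions on $X^{(k)}$,
\begin{equation}\label{P:eqn}
P=\frac1{n(n-1)(n-2)}\sum_{i,j,l}\Pi_{G_{ijl}}\succeq0 .
\end{equation}

For a nonzero $u\in X$, let $B_u$ be the abelian group generated by the $N/2$
disjoint transpositions $(x,\,x+u)$, and let $A_u$ be its subgroup of even
permutations. Most elements of $A_u$ need exponentially many simple
permutations to implement. Nevertheless, the whole group is controlled by
$\Sigma$ at the cost of a factor $O(n)$.

\begin{theorem}\label{swap:theorem}
Let $v$ be a vector in a representation of $\Sym(X)$ such that
$d_v(\gen s)^2\le\gamma$ for all $s\in\Sigma$. Then
$d_v(A_u)^2\le512\,n\gamma$ for all $u\ne0$.
\end{theorem}

The proof is in Section~\ref{swap:section}.

\section{Proof of Theorem~\ref{gap:theorem}}

If $b$ is the first bit of the first string, then $(-1)^b$ sums to zero over
$X^{(k)}$ and is an eigenfunction of $P$ with eigenvalue $1-1/n$. So
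$\gap(P)\le1/n$.

For the other inequality, call a representation of $\Sym(X)$ {\em admissible}
if no nonzero vector in it is fixed by $\Alt(X)$. We need two lemmas.

\begin{lemma}\label{vector:lemma}
Some admissible representation contains a unit vector $v$ with
$d_v(\gen s)^2\le\gap(P)$ for all $s\in\Sigma$.
\end{lemma}

\begin{lemma}\label{shuffle:lemma}
For every unit vector $v$ in an admissible representation, the average of
$d_v(A_u)^2$ over $u\ne0$ is at least $1/4$.
\end{lemma}

Together with Theorem~\ref{swap:theorem} they give $1/4\le512\,n\gap(P)$,
which is the required bound.

\begin{proof}(of Lemma~\ref{vector:lemma})
Let $U$ be the space of functions on $X^{(k)}$ that sum to zero. Since
$k\le N-2$, the group $\Alt(X)$ is transitive on $X^{(k)}$, so $U$ is
admissible. To treat all coordinates alike, we use a whole eigenspace in place
of one eigenvector. Let $\Sym(X)$ act by left multiplication on the linear
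operators on $U$, with inner product $\tr(S^*T)$. This is a sum of copies of
$U$, so it is admissible too.

Let $R$ be the orthogonal projection of $U$ onto the eigenspace of $P$ with
eigenvalue $1-\gap(P)$, and put $v=R/\sqrt{\tr R}$. Then
\[
d_v(G_{ijl})^2=\tr\big((I-\Pi_{G_{ijl}})R\big)/\tr R .
\]
By~(\ref{P:eqn}) these numbers have average $\gap(P)$. They are all equal,
because the permutations of the $n$ coordinates commute with $P$, hence with
$R$, and conjugate any $G_{ijl}$ to any other. Finally, each $\gen s$ is a
subgroup of some $G_{ijl}$.
\end{proof}

For Lemma~\ref{shuffle:lemma}, put $Q_u=I-\Pi_{A_u}$. For a plane $L$, let
$D_L$ be the sum of $Q_u$ over the three nonzero $u\in L$. The three groups
$A_u$ involved lie in the group $\Gamma_L\cong S_4^{N/4}$ of permutations that
map each coset of $L$ to itself. So $D_L$ can be computed from the
representations of $S_4$. We do this in Section~\ref{odds:section}, with the
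following outcome.

\begin{lemma}\label{local:lemma}
On the trivial and sign representations of $\Gamma_L$ we have $D_L=0$. On
every other irreducible representation of $\Gamma_L$ we have
$D_L\succeq\frac32I$.
\end{lemma}

\begin{proof}(of Lemma~\ref{shuffle:lemma})
Let $D=\sum_{u\ne0}Q_u$. By Lemma~\ref{local:lemma},
$D_L^2\succeq\frac32D_L$ in any representation. Two distinct nonzero vectors
lie in exactly one plane, and one nonzero vector lies in $(N-2)/2$ planes.
Since $Q_u^2=Q_u$,
\[
D^2-D=\sum_{u\ne u'}Q_uQ_{u'}=\sum_L(D_L^2-D_L)
\succeq\frac12\sum_LD_L=\frac{N-2}4\,D .
\]
As $D\succeq0$, every nonzero eigenvalue of $D$ is at least $(N+2)/4$.

Suppose that $Dy=0$. Then $D_Ly=0$ for every $L$, so by
Lemma~\ref{local:lemma} the even permutations in every $\Gamma_L$ fix $y$. Any
three points of $X$ lie in a coset of some plane, so all $3$-cycles fix $y$.
These generate $\Alt(X)$, and therefore $y=0$. We conclude that
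$\sum_{u\ne0}d_v(A_u)^2=\langle v,Dv\rangle\ge(N+2)/4$.
\end{proof}

\section{Proof of Theorem~\ref{mix:theorem}}

Let $M=|X^{(k)}|\le2^{nk}$. By~(\ref{P:eqn}) and Theorem~\ref{gap:theorem},
the eigenvalues of $P$ on the functions that sum to zero lie in
$[0,\,1-1/(2048n)]$. So $P^T$ differs from the matrix with all entries $1/M$
by at most $e^{-T/(2048n)}$ in operator norm, and hence in each entry. For
$T\ge2048\,n\,(nk+\ln(1/\eps))$ this gives
\begin{equation}\label{pointwise:eqn}
|P^T(x,y)-1/M|\le\eps/M\qquad\text{for all }x,y\in X^{(k)}.
\end{equation}
Summing over $y$ bounds the total variation distance by $\eps/2$. \qed

\section{Proof of Theorem~\ref{swap:theorem}}\label{swap:section}

Let $V$ be the representation containing $v$, and put
$\delta=\sqrt{n\gamma}$. By Lemma~\ref{basic:lemma}(a),
\begin{equation}\label{layer:eqn}
d_v(H)\le\delta\quad\text{if $H$ is generated by at most $n$ commuting simple
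permutations.}
\end{equation}
For a plane $L$, let $K_L$ be the group of permutations that translate each
coset of $L$ by an element of $L$, chosen separately for each coset.

\begin{lemma}\label{plane:lemma}
$d_v(K_L)\le16\,\delta$ for every plane $L$.
\end{lemma}

We first deduce the theorem. The transpositions generating $B_u$ are indexed
by the vector space $Y=X/\{0,u\}$. A character of $B_u$ is given by its values
on them, that is, by a function $\chi:Y\to\{\pm1\}$. It is trivial on $A_u$ if
and only if $\chi$ is constant. The planes $L$ containing $u$ correspond to
the nonzero $y\in Y$, and the character is trivial on $K_L\cap B_u$ if and
only if $\chi$ has period $y$.

The periods of a nonconstant function form a proper subspace of $Y$. So a
character that is nontrivial on $A_u$ is nontrivial on $K_L\cap B_u$ for at
least half of the planes $L\ni u$. Decomposing $v$ according to the characters
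of $B_u$, and averaging over these planes, we get
\[
d_v(A_u)^2\le2\,\mathbb E_L\,d_v(K_L\cap B_u)^2
\le2\,\mathbb E_L\,d_v(K_L)^2\le512\,\delta^2 ,
\]
which is Theorem~\ref{swap:theorem}.

\begin{proof}(of Lemma~\ref{plane:lemma})
Write the points of $X$ as $(a,b,z)$, with $a,b\in\F$, $z\in\F^m$ and $m=n-2$.
After renaming the coordinates, $L$ has a basis of the form $(1,0,p)$,
$(0,1,q)$. Let $K$ be the abelian group of all maps
\[
\kappa_{f,g}:(a,b,z)\mapsto(a+f(z),\,b+g(z),\,z),\qquad f,g:\F^m\to\F .
\]
The linear map $(a,b,z)\mapsto(a,b,z+ap+bq)$ conjugates $K$ to $K_L$. It lies
in the group generated by the $2m$ commuting simple permutations that add $a$
or $b$ to one $z_i$. By Lemma~\ref{basic:lemma},
$d_v(K_L)\le d_v(K)+2\sqrt2\,\delta$. It is therefore enough to show that
$w=v-\Pi_Kv$ has norm at most $13\delta$.

The characters of $K$ are indexed by pairs of functions
$\phi,\psi:\F^m\to\F$. Thus $V$ is the orthogonal sum of spaces
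$V_{\phi,\psi}$, on which $\kappa_{f,g}$ acts as
$(-1)^{\sum_z(\phi(z)f(z)+\psi(z)g(z))}$. View $\phi$ and $\psi$ as
multilinear polynomials in $z_1,\dots,z_m$, with $\deg0=-\infty$. Split the
pairs other than $(0,0)$ into three classes:
\[
\Lambda_0:\ \max(\deg\phi,\deg\psi)=m,\qquad
\Lambda_1:\ \deg\psi<\deg\phi<m,\qquad
\Lambda_2:\ \deg\phi\le\deg\psi<m .
\]
Let $J_i$ be the orthogonal projection onto the sum of the spaces in class
$\Lambda_i$. Since $\Pi_K$ projects onto $V_{0,0}$, we have
$\|w\|^2=\sum_i\|J_iw\|^2$. We bound the three terms.

A polynomial $\phi$ has degree $m$ if and only if $\sum_z\phi(z)=1$ in $\F$.
So $\Lambda_0$ consists of the characters that are nontrivial on the group
$H_0$ generated by the two bit flips $\kappa_{1,0}$ and $\kappa_{0,1}$.
By~(\ref{layer:eqn}),
\begin{equation}\label{J0:eqn}
\|J_0w\|=\|J_0v\|=d_v(H_0)\le\delta .
\end{equation}

For the other two classes we use the following fact. If $0\le\deg\phi<m$ and
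$\ell:\F^m\to\F$ is a uniformly random affine function, then for every $\psi$
\begin{equation}\label{degree:eqn}
\Pr[\deg(\psi+\ell\phi)<\deg\phi]\le\tfrac14,\qquad
\Pr[\deg(\psi+\ell\phi)\le\deg\phi]\le\tfrac12 .
\end{equation}
Indeed, take a monomial $\mu$ of top degree in $\phi$ and a variable $z_i$
missing from $\mu$. The monomial $z_i\mu$ does not occur in $\phi$, so it is
not cancelled in $z_i\phi$, and $\deg(z_i\phi)=\deg\phi+1$. Hence $\ell$ and
$\ell+z_i$ cannot both satisfy the second event. Also, each of $\phi$,
$z_i\phi$ and $(1+z_i)\phi$ has degree at least $\deg\phi$. So at most one of
$\ell$, $\ell+1$, $\ell+z_i$, $\ell+1+z_i$ satisfies the first event.

Let $H_1$ be the group of the maps $h_\ell:(a,b,z)\mapsto(a+\ell(z)b,\,b,\,z)$
with $\ell$ affine. It is generated by the $m+1$ commuting simple permutations
with $\ell=1,z_1,\dots,z_m$. Substitution shows that
$h_\ell^{-1}\kappa_{f,g}h_\ell=\kappa_{f+\ell g,\,g}$, so $h_\ell$ maps
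$V_{\phi,\psi}$ onto $V_{\phi,\,\psi+\ell\phi}$. If a vector $y$ is fixed by
$H_1$, then its components satisfy
$\|y_{\phi,\psi}\|=\|y_{\phi,\,\psi+\ell\phi}\|$ for all $\ell$. The first
bound in~(\ref{degree:eqn}) then gives
\[
\|J_1y\|^2=\sum_{\phi,\psi}\|y_{\phi,\psi}\|^2\,
\Pr[(\phi,\psi+\ell\phi)\in\Lambda_1]\le\tfrac14\|y\|^2 ,
\]
since the probability is zero unless $0\le\deg\phi<m$. Take $y=\Pi_{H_1}w$, so
that $\|y\|\le\|w\|$. As $H_1$ normalizes $K$, the projections $\Pi_{H_1}$ and
$\Pi_K$ commute. Hence $\|w-y\|=\|(I-\Pi_K)(I-\Pi_{H_1})v\|\le\delta$
by~(\ref{layer:eqn}). This proves the first of the inequalities
\begin{equation}\label{J12:eqn}
\|J_1w\|\le\tfrac12\|w\|+\delta,\qquad
\|J_2w\|\le\tfrac1{\sqrt2}\|w\|+\delta .
\end{equation}
For the second, repeat the argument with the roles of $a,b$ and of $\phi,\psi$
exchanged. Pairs in $\Lambda_2$ have $0\le\deg\psi<m$, so the second bound
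in~(\ref{degree:eqn}) gives $\Pr[(\phi+\ell\psi,\psi)\in\Lambda_2]\le\frac12$
for every pair $(\phi,\psi)$.

By~(\ref{J0:eqn}), (\ref{J12:eqn}) and the triangle inequality in
$\mathbb R^3$,
\[
\|w\|\le\sqrt{\tfrac14+\tfrac12}\;\|w\|+\sqrt3\,\delta .
\]
Therefore $\|w\|\le(6+4\sqrt3)\,\delta\le13\,\delta$.
\end{proof}

\section{Odds and Ends}\label{odds:section}

\begin{proof}(of Lemma~\ref{local:lemma})
The first claim holds because $A_u$ consists of even permutations. For the
second, let $L=\{0,u_1,u_2,u_3\}$ and $t=N/4\ge16$. Let
$W=W_1\otimes\dots\otimes W_t$ be an irreducible representation of
$\Gamma_L\cong S_4^t$ other than the trivial and sign representations. We must
show that $\sum_{i=1}^3\Pi_{A_{u_i}}$ has norm at most $3/2$ on $W$.

Label the points $x,x+u_1,x+u_2,x+u_3$ of each coset by $0,1,2,3$. Then
$B_{u_i}=C_i^t$, where
\[
C_1=\gen{(01),(23)},\qquad C_2=\gen{(02),(13)},\qquad C_3=\gen{(03),(12)}.
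\]
In a representation of $S_4$, let $\pi_i^\pm$ be the projection onto the
vectors on which both generators of $C_i$ act as $\pm1$. The only characters
of $B_{u_i}$ that are trivial on $A_{u_i}$ are $1$ and the sign. So on $W$,
\[
\Pi_{A_{u_i}}=F_i^++F_i^-,\qquad
F_i^\pm=\pi_i^\pm\otimes\dots\otimes\pi_i^\pm .
\]
In each of the five irreducible representations of $S_4$, and for each sign,
either $\pi_1^\pm,\pi_2^\pm,\pi_3^\pm$ all vanish, or they project onto lines
spanned by three unit vectors with a common pairwise inner product. The table
gives this inner product.
\[
\begin{array}{c|ccccc}
&\text{trivial}&\text{sign}&\text{standard}&
\text{standard}\otimes\text{sign}&\text{two-dimensional}\\ \hline
\pi^+&1&\text{vanish}&0&\text{vanish}&-1/2\\
\pi^-&\text{vanish}&1&\text{vanish}&0&-1/2
\end{array}
\]
To check it, realize the standard representation on the vectors of
$\mathbb C^4$ with sum zero. The unit vectors for $\pi^+$ are
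$\frac12(1,1,-1,-1)$, $\frac12(1,-1,1,-1)$ and $\frac12(1,-1,-1,1)$, and no
nonzero vector is negated by two disjoint transpositions. Tensoring with the
sign exchanges the two rows. The two-dimensional representation consists of
the vectors of $\mathbb C^3$ with sum zero, where $S_4$ permutes the three
pairings of four points. Both generators of $C_i$ fix the $i$-th pairing and
exchange the other two. The unit vectors are the cyclic shifts of
$(2,-1,-1)/\sqrt6$ for $\pi^+$, and of $(0,1,-1)/\sqrt2$ for $\pi^-$.

It follows that $\sum_i(F_i^++F_i^-)$ is either zero, or a sum of projections
onto three or six unit vectors. The norm of such a sum is the largest
eigenvalue of the Gram matrix of the vectors.

Suppose that just one sign contributes. The three vectors have a common inner
product $c$, which is a product of $t$ entries from one row of the table. By
the choice of $W$ these entries are not all $1$, so $-\frac12\le c\le\frac14$.
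The eigenvalues of the Gram matrix are $1+2c$ and $1-c$, and both are at most
$3/2$.

If both signs contribute, then every $W_j$ is two-dimensional. Each of the six
vectors is orthogonal to the other one with the same index $i$. Its inner
products with the remaining four are at most
$(\sqrt3/2)^t\le(3/4)^8<1/8$ in absolute value. The absolute row sums of the
Gram matrix, and hence its eigenvalues, are at most $3/2$.
\end{proof}

\begin{proof}(of Corollary~\ref{adaptive:corollary})
We may assume that the adversary is deterministic, makes exactly $k$ queries,
and never asks for an input--output pair that it already knows. Each possible
transcript then specifies two tuples $x,y\in X^{(k)}$, and it occurs exactly
when the permutation maps $x$ to $y$. For a uniform permutation this has
probability $1/M$. By~(\ref{pointwise:eqn}), the two distributions on
transcripts are within total variation distance $\eps/2$.
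\end{proof}

\section{Some concluding remarks}

Theorem~\ref{gap:theorem} determines the gap up to a constant factor for every
$k\le2^n-2$. When $k=2^n-2$, the group $\Alt(X)$ acts simply transitively on
$X^{(k)}$. So the Cayley graph of $\Alt(X)$ generated by $\Sigma$, which has
degree $O(n^3)$, has gap $\Theta(1/n)$. The bound in~\cite{BH08} was
$\Omega(2^{-n}/n^2)$. We have not tried to optimize the constant $2048$.

The order of the mixing time is not settled by our argument. In $T$ steps the
walk reaches at most $(16n^3)^T$ of the at least $(N/e)^k$ states, so
$\tau(1/4)=\Omega(nk/\log n)$, while Theorem~\ref{mix:theorem} gives
$O(n^2k)$. For constant $\eps$ and $k$ polynomial in $n$, the bound
of~\cite{GHP25} is better than ours and is tight up to logarithms. It would be
interesting to know whether $nk$ times a power of $\log n$ steps suffice for
all $k$.

\end{document}
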